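\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\DR}{DR}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\s}{\mathcal}
\newcommand{\f}{\mathfrak}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Weyl group covers and cycles on abelian sixfolds]{Weyl group covers and algebraic cycles on very general abelian sixfolds}
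\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational Chow ring of a very general complex abelian sixfold is not generated by divisors, and that it is not finitely generated over the subring which the divisors generate. The new cycles come from $W(E_6)$-covers of the projective line. They are detected by a cohomology class with values in an exterior power of $H_1$, which we compute on a degenerate cover in terms of the invariant polynomials of the Weyl group. In dimensions four, five and six we find all Beauville levels in which such classes occur.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a very general polarized complex abelian variety of dimension $g$. Let $\CH^*(A)$ be its Chow ring with rational coefficients, and let $D^*(A)$ be the subring generated by divisors. This subring contains all zero-cycles \cite{Bl,Be86} and maps onto the ring of Hodge classes \cite{Mat}. The known cycles outside of it all come from descriptions of $A$ in terms of curves. For $g=3$, Nori \cite{No89} showed that the Ceresa cycles \cite{Ce} of the Jacobians isogenous to $A$ span an infinite-dimensional subspace of the Griffiths group. Fakhruddin \cite{Fa} proved the corresponding result for $g=5$ using Prym varieties, and Qui\~nones Estrella \cite{QE} found a nonzero class in a higher Griffiths group for $g=4$. For $g\geq 6$ the variety $A$ is not isogenous to a Jacobian or to a classical Prym variety, and to our knowledge it has been open whether $\CH^*(A)=D^*(A)$.

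In this paper we answer the question for $g=6$. Recall Beauville's decomposition \cite{Be86}
\[
\CH^p(A)=\bigoplus_s \CH^p(A)_{(s)},
\]
where $[n]^*$ acts on the summand of \textbf{level} $s$ as $n^{2p-s}$. We prove the following:
\begin{enumerate}
\item for $g=6$, the spaces $\CH^5(A)_{(3)}$, $\CH^5(A)_{(4)}$ and $\CH^4(A)_{(3)}$ are infinite-dimensional modulo $D^*(A)$. The same is true of the one-cycles of level $s$ whenever
\begin{equation}\label{range}
4\leq g\leq 6 \qquad\text{and}\qquad \frac{g-1}{2}\leq s\leq g-2,
\end{equation}
see Theorem \ref{MainThm} and Corollary \ref{Codim4};
\item for $4\leq g\leq 6$, the invariant which detects these cycles vanishes in all other levels, in every codimension, see Proposition \ref{Vanishing};
\item for $4\leq g\leq 6$, the ring $\CH^*(A)$ is not finitely generated as a $D^*(A)$-algebra, see Theorem \ref{NotFG}.
\end{enumerate}
The following subsections describe the cycles and place the results in context.

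\subsection{Curves from $W(E_6)$-covers}
Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} proved Kanev's conjecture that a general principally polarized abelian sixfold is the Prym--Tyurin variety of a $W(E_6)$-cover $X\to\PP^1$ with $24$ branch points. Each element $\lambda$ of the root lattice then gives a map $u_\lambda\colon X\to A$. Our cycles are the Beauville components of the curves $u_{\lambda*}[X]$, and of the same curves on isogenous varieties. The next example shows why they are not polynomials in divisors.

\begin{eg}
Let the base of the cover break into a central line carrying ten branch points and four tails carrying $4$, $4$, $4$ and $2$ branch points. Suppose that the monodromy on the central line is $W(A_2)$ and that each tail carries a single reflection. Then $A$ degenerates, up to isogeny, to $JC\times E\times E'\times E''$, where $C$ has genus three and the other factors are elliptic curves. The curve $u_\lambda(X)$ breaks into translates of the elliptic factors and translates of curves in $JC$. The latter are indexed by the vectors $\mu$ in the Weyl orbit of $\lambda$.

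The curve indexed by $\mu$ has a Ceresa class which is a cubic function of $\mu$. The sum of these classes is zero, because $W(E_6)$ has no cubic invariant. However, the curve indexed by $\mu$ is also displaced in the elliptic directions. The displacement is linear in $\mu$ and in the points where the tails are attached, and these points can be moved without changing the abelian variety. Moving two or three of them weights the Ceresa classes by a quadratic or cubic function of $\mu$. The weighted sums are the Weyl averages of polynomials of degrees $5$ and $6$. They do not vanish, and this gives the cycles of levels $3$ and $4$.
\end{eg}

\subsection{Relationship with previously known results}
The range \eqref{range} consists of the five pairs
\[
(g,s)=(4,2),\ (5,2),\ (5,3),\ (6,3),\ (6,4),
\]
and we treat them uniformly using the root systems $D_4$, $D_5$ and $E_6$. For $(5,2)$ Fakhruddin \cite{Fa} proved more, since his cycles are independent modulo algebraic equivalence. The existence of one nontrivial cycle for $(4,2)$ is the subject of \cite{QE}. The last three cases appear to be new. Engel, de Gaay Fortman and Schreieder \cite{EGS} determined the integral cohomology classes of curves on a very general principally polarized sixfold. That question disappears with rational coefficients and is independent of ours.

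Several of our tools are borrowed. Invariants of higher Ceresa cycles in families were studied by Ikeda \cite{Ik} and Voisin \cite{Vo}, and our invariant in level one is Johnson's homomorphism \cite{Jo,Ha}. Using isogenies to produce infinitely many cycles is Nori's idea \cite{No89}, and reducing to a genus three Ceresa cycle by degeneration follows \cite{Fa}. Lemma \ref{Gabber} is a version of an argument of Gabber \cite[Appendix]{CT}. Proposition \ref{Vanishing} is an application of Nori's connectivity method \cite{No93}; compare the conjecture formulated in \cite{Fa}.

\subsection{Algebraic equivalence and higher dimensions}
We do not decide whether our cycles on sixfolds are algebraically equivalent to zero, so it remains open whether the classical Griffiths group of a very general abelian sixfold is nonzero. Our degeneration cannot settle this, because the part of the limit cycle which we detect is algebraically trivial. We also construct no cycles for $g\geq 7$, where no analogue of the theorem of \cite{ADFIO} is known.

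\section{Review of cycle classes on abelian schemes}

\begin{ntn}
Varieties are complex, and Chow groups and cohomology groups have rational coefficients unless we say otherwise. Let $\pi\colon\s{A}\to B$ be a polarized abelian scheme of relative dimension $g$ over a smooth connected variety. We write $\HH$ for the local system of the first homology groups of the fibres. We write $\theta$ both for the polarization and for the corresponding flat section of $\Lambda^2\HH$. For $0\leq k\leq g$ we set
\[
\VV^k:=\Lambda^k\HH\,/\,\theta\wedge\Lambda^{k-2}\HH .
\]
\end{ntn}

\subsection{The invariant of a family of curves}
The fibrewise universal cover of $\s{A}$ is a torsor under the integral homology of the fibres. Let $\zeta\in H^1(\s{A},\pi^*\HH)$ be its class. For $B$-morphisms $f,f'\colon Y\to\s{A}$ and a homomorphism $h\colon\s{A}\to\s{A}'$ we have
\begin{equation}\label{additive}
(f+f')^*\zeta=f^*\zeta+f'^*\zeta,\qquad h^*\zeta'=h_*\zeta .
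\end{equation}
We multiply classes with values in $\Lambda^*\HH$ using the cup and wedge products together. With the usual sign rule, classes of degree one with values in $\HH$ commute with each other.

Pairing with $\zeta^m$ identifies $\Lambda^m\HH^\vee$ with $R^m\pi_*\QQ$. By the Leray--Hirsch theorem we therefore get a decomposition
\begin{equation}\label{LH}
H^{m}(\s{A})=\bigoplus_s H^s(B,\Lambda^{m-s}\HH^\vee).
\end{equation}
It is compatible with products, and $[n]^*$ acts on the $s$-th summand as $n^{m-s}$. For a cycle $\s{Z}$ of codimension $p$ we let $\cl_s(\s{Z})\in H^s(B,\Lambda^{2p-s}\HH^\vee)$ be the $s$-th component of its class.

\begin{dfn}
Let $\s{Z}$ have codimension $g-1$ and let $1\leq s\leq g-2$. We define $\delta_s(\s{Z})\in H^s(B,\VV^{s+2})$ to be the image of
\[
\pi_*\big([\s{Z}]\cup\zeta^{s+2}\big)\in H^s(B,\Lambda^{s+2}\HH).
\]
\end{dfn}

Up to a nonzero constant, $\delta_s(\s{Z})$ is the image of $\cl_s(\s{Z})$ under $\Lambda^{2g-2-s}\HH^\vee\cong\Lambda^{s+2}\HH\to\VV^{s+2}$. It commutes with base change, and with pushforward along isogenies that preserve the polarization up to a scalar. If $\s{X}\to B$ is a family of smooth projective curves and $f\colon\s{X}\to\s{A}$ is a $B$-morphism, then the projection formula shows that $\delta_s(f_*[\s{X}])$ is the image in $H^s(B,\VV^{s+2})$ of
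\begin{equation}\label{integral}
\int_{\s{X}/B}(f^*\zeta)^{s+2}.
\end{equation}

\begin{eg}\label{Johnson}
Let $\s{C}\to B$ be a family of curves of genus three with a section, embedded in its Jacobian by means of that section, and let $\nu:=\delta_1(\s{C})\in H^1(B,\VV^3)$. For the universal pointed curve, the restriction of $\nu$ to the Torelli group is a nonzero multiple of the primitive part of the Johnson homomorphism, and so $\nu\neq0$ \cite{Jo,Ha}. Hence $\nu\neq 0$ whenever the image of $\pi_1(B)$ has finite index in the pointed mapping class group.
\end{eg}

\subsection{Classes at the generic point}
Let $Y$ be a smooth connected variety, $\LL$ a local system of finite-dimensional $\QQ$-vector spaces on $Y$, and $c\in H^m(Y,\LL)$. We call $c$ \textbf{generically zero} if it vanishes on a dense Zariski open subset, and \textbf{generically nonzero} otherwise.

Let $\{z\}$ denote the class in $H^1$ defined by an invertible function $z$. If $Y_1\subset Y$ is a smooth divisor with equation $z$, then the residue map $H^{m+1}(Y\setminus Y_1,\LL)\to H^m(Y_1,\LL)$ satisfies
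\begin{equation}\label{residue}
\operatorname{res}(c\cup\{z\})=\pm c|_{Y_1}.
\end{equation}

\begin{lem}\label{Restrict}
Let $h\colon Y'\to Y$ be a morphism of smooth connected varieties.
\begin{enumerate}
\item If $c$ is generically zero, then so is $h^*c$.
\item If $h$ is dominant and generically finite, then the converse holds.
\item If $\dim h(Y')<m$, then $h^*c$ is generically zero.
\end{enumerate}
\end{lem}
\begin{proof}
After shrinking $Y'$, the map $h$ factors through a dominant map to a smooth connected affine locally closed subvariety $Z\subset Y$. This proves (3), since $H^m(Z,\LL)=0$ for $m>\dim Z$.

For (1) we may assume $Y'=Z$. Near its generic point, $Z$ is reached from $Y$ by a chain of smooth principal divisors, so it suffices to treat one such divisor $Y_1$. Suppose that $c$ vanishes on a dense open subset $U$. Remove from $Y$ the components of $Y\setminus U$ other than $Y_1$. Then $c$ vanishes on $Y\setminus Y_1$, and so $c|_{Y_1}=0$ by \eqref{residue}.

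Statement (2) follows by taking the trace over an open set where $h$ is finite and \'etale.
\end{proof}

For an elliptic curve $E$, let $\xi_E\in H^1(E,H_1(E))$ be its class $\zeta$.

\begin{lem}\label{Gabber}
If $c$ is generically nonzero, then for all but countably many elliptic curves $E$ the class $c\times\xi_E$ is generically nonzero on $Y\times E$.
\end{lem}
\begin{proof}
By \eqref{residue}, applied along $z=0$, the class $c\times\{z\}$ is generically nonzero on $Y\times\CC^*$.

Suppose that the lemma fails. The pairs consisting of an elliptic curve $E$ and a proper closed subset of $Y\times E$ form countably many algebraic families. In each family, the condition that $c\times\xi_E$ vanishes on the complement is constructible, by generic topological local triviality \cite{Ve}. We therefore find a non-isotrivial elliptic scheme $\s{E}$ over a smooth curve $S$ and a proper closed subset $\s{D}\subset Y\times\s{E}$ such that $c\times\xi_{\s{E}_t}$ vanishes on $U_t:=(Y\times\s{E}_t)\setminus\s{D}_t$ for all $t\in S$.

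After a finite base change, add to $S$ a point $0$ of multiplicative reduction, and extend $\s{E}$ to a smooth group scheme with fibre $\CC^*$ over $0$. For dimension reasons the closure of $\s{D}$ does not contain $Y\times\CC^*$. Let $U_0\neq\emptyset$ be its complement in that fibre. Tate's uniformization gives maps $\rho_t\colon\CC^*\to\s{E}_t$ for small $t$ which depend continuously on $t$, with $\rho_0$ the identity. For $t\neq 0$ we have $\rho_t^*\xi_{\s{E}_t}=\{z\}\otimes v$ with $v\neq0$. Any compact subset of $U_0$ is carried into $U_t$ by $\mathrm{id}\times\rho_t$ when $t$ is small. Hence $c\times\{z\}$ pairs to zero with every $\LL^\vee$-valued cycle in $U_0$. It thus vanishes on $U_0$, a contradiction.
\end{proof}

\subsection{The very general abelian variety}
Let $\s{M}$ be the connected moduli variety of principally polarized abelian varieties of dimension $g$ with symplectic level three structure. Let $K$ be its function field. From now on $A$ denotes the fibre of the universal family over an algebraic closure $\overline{K}$. A very general closed fibre is isomorphic to $A$ as an abstract group scheme \cite[Lem.~2.1]{Vi}, and isogenies induce isomorphisms of $\CH^*$ and $D^*$. So the statements of the introduction may be proved for this $A$.

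For a local system $\LL$ on $\s{M}$ we put
\[
\s{H}^s(\LL):=\varinjlim_U H^s(U,\LL),
\]
where $U$ runs over the connected affine varieties \'etale over $\s{M}$ with a $K$-embedding of their function field in $\overline{K}$. Spreading out cycles gives a ring homomorphism $\cl$ which takes $\CH^p(A)_{(s)}$ to $\s{H}^s(\Lambda^{2p-s}\HH^\vee)$. It also gives maps
\[
\delta_s\colon\CH^{g-1}(A)\to\s{H}^s(\VV^{s+2}),
\]
which factor through the component of level $s$.

The monodromy of each $U$ is Zariski dense in $\Sp_{2g}$. So the $\VV^k$ are irreducible and pairwise non-isomorphic, and $\Lambda^m\HH^\vee$ is the direct sum of the $\VV^k$ with $k\equiv m \pmod 2$ and $k\leq\min(m,2g-m)$. We call a class in $\s{H}^s(\Lambda^m\HH^\vee)$ \textbf{ordinary} if its components in $\s{H}^s(\VV^k)$ vanish for all $k>s$.

\begin{lem}\label{Ordinary}
The ordinary classes span a subring which contains $\cl(D^*(A))$. In particular, $\delta_s$ vanishes on $D^{g-1}(A)$.
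\end{lem}
\begin{proof}
The local system $\VV^k$ is a summand of $\HH^{\otimes k}$, and it does not occur in $\HH^{\otimes m}$ for $m<k$. Hence products of ordinary classes are ordinary. The class of a divisor has components in $\s{H}^0(\Lambda^2\HH^\vee)=\QQ\theta$, in $\s{H}^1(\HH^\vee)$ and in $\s{H}^2(\QQ)$, and these are ordinary.
\end{proof}

\section{Curves from Weyl group covers}

\subsection{Prym--Tyurin varieties}
Let $R$ be an irreducible simply laced root system of rank $r$, with Weyl group $W$, root lattice $Q$, and $\f{h}:=Q\otimes\QQ$. We normalize the inner product so that roots have square $2$, and we use it to identify $\f{h}$ with its dual. By a \textbf{$W$-cover} we mean a connected Galois cover $X\to\PP^1$ with group $W$ and with $2g+2r$ branch points, the local monodromy at each being a reflection. Let
\[
P(X):=\big((JX\otimes Q)^W\big)^0 .
\]
By the Riemann--Hurwitz formula $(H^1(X)\otimes\f{h})^W$ has dimension $(2g+2r)-2r$, so $P(X)$ is an abelian variety of dimension $g$.

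For $\lambda\in Q$ we define
\begin{equation}\label{ulambda}
u_\lambda\colon X\to P(X),\qquad u_\lambda(x):=|W|\sum_{w\in W}[wx]\otimes w\lambda .
\end{equation}
The sum lies in $JX\otimes Q$ because $\sum_w w\lambda=0$. It is $W$-invariant, and the factor $|W|$ moves it into the identity component. The map $u_\lambda$ is additive in $\lambda$, and
\begin{equation}\label{equivariance}
u_\lambda(wx)=u_{w^{-1}\lambda}(x).
\end{equation}

\begin{prop}\label{Dominant}
Let $(R,g)$ be one of $(D_4,4)$, $(D_4,5)$, $(D_5,5)$, $(E_6,6)$. Then the Hurwitz space of $W$-covers is irreducible, and the period map of the family $P(X)$ has generic rank $g(g+1)/2$.
\end{prop}
\begin{proof}
Irreducibility is Kanev's theorem \cite{Ka}. The rank of the period map is unchanged by isogenies.

For $E_6$, the variety $P(X)$ is isogenous to the Prym--Tyurin variety of the associated cover of degree $27$, since both are the factor of $JX$ attached to the reflection representation. By the main theorem of \cite{ADFIO}, these Prym--Tyurin varieties dominate the moduli space of principally polarized sixfolds.

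For $D_r$ we use that the Prym varieties of connected \'etale double covers $\widetilde{Y}\to Y$, with $Y$ of genus $g+1$, dominate the moduli space when $g\leq5$ \cite{Be77}. In our cases $2r\geq g+3$, so a general such $Y$ is a simply branched cover of $\PP^1$ of degree $r$ \cite{AC}. It has $2g+2r$ branch points. The monodromy group of $\widetilde{Y}\to\PP^1$ is generated by reflections of $W(D_r)$, surjects onto $S_r$, and is transitive on the $2r$ sheets. It is therefore all of $W(D_r)$. The Galois closure $X$ is a $W$-cover, and $P(X)$ is isogenous to the Prym variety of $\widetilde{Y}\to Y$.
\end{proof}

\subsection{A degenerate cover}\label{Degenerate}
Choose roots $\alpha_1,\ldots,\alpha_r$ whose reflections $s_1,\ldots,s_r$ generate $W$, with $\langle\alpha_1,\alpha_2\rangle=-1$. They form a basis of $Q$, and we let $\gamma_1,\ldots,\gamma_r$ be the dual basis of linear forms. Put $W_0:=\langle s_1,s_2\rangle\cong S_3$. Write $\alpha_1=\varepsilon_1-\varepsilon_2$ and $\alpha_2=\varepsilon_2-\varepsilon_3$ with $\varepsilon_1+\varepsilon_2+\varepsilon_3=0$, and set $y_j:=\langle\varepsilon_j,\cdot\rangle$. Choose also subsets
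\[
S\subset I\subset\{3,\ldots,r\}\qquad\text{with}\qquad |S|=s-1,\quad |I|=g-3 .
\]

We build a nodal curve from the following data:
\begin{itemize}
\item a connected Galois $W_0$-cover $X_0\to\PP^1$ with ten branch points whose monodromies are reflections, together with points $x_3,\ldots,x_r\in X_0$ lying over distinct unbranched points;
\item for $3\leq i\leq r$, a double cover $E_i\to\PP^1$ with involution $s_i$ and an unramified point $p_i\in E_i$. It has four branch points if $i\in I$ and two otherwise.
\end{itemize}
For $i\in I$ we take a ramification point as the origin of $E_i$, so that $s_i=-1$. We glue $W\times_{W_0}X_0$ to each $W\times_{\langle s_i\rangle}E_i$ by identifying $(w,x_i)$ with $(w,p_i)$ for all $w\in W$. The result $X$ is connected because the $s_i$ generate $W$. It is an admissible $W$-cover of a stable pointed curve of genus zero, it is \'etale over the nodes, and it has $10+2(r-2)+2(g-3)=2g+2r$ branch points.

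The quotient $C$ of $X_0$ by the stabilizer of $\varepsilon_1$ is a trigonal curve of genus three. Let $\pi_1\colon X_0\to C$ be the quotient map, and let $\pi_j:=\pi_1\circ w$ for any $w\in W_0$ with $w^{-1}\varepsilon_1=\varepsilon_j$. Thus $\pi_1(x)+\pi_2(x)+\pi_3(x)$ is a divisor of the trigonal pencil.

We now let the data vary. The space of all $(X_0,x_3,\ldots,x_r)$ dominates the moduli space of pointed curves $(C,\pi_1(x_3))$, so its fundamental group has image of finite index in the pointed mapping class group. By the Lefschetz theorem the same holds for a suitable smooth connected curve $T_0$ which carries a family of such data. Let $\s{X}_0\to T_0$ be this family, let $\s{J}\to T_0$ be the family of Jacobians $JC$, and let $\VV^3_C$ be its local system $\VV^3$. By Example \ref{Johnson}, the class $\nu\in H^1(T_0,\VV^3_C)$ is nonzero on every dense open subset.

By Lemma \ref{Gabber} we can choose the elliptic curves $E_i$, $i\in I$, pairwise non-isogenous and such that
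\begin{equation}\label{nonzero}
\nu\times\prod_{i\in S}\xi_{E_i}\quad\text{is generically nonzero on}\quad T_0\times\prod_{i\in S}E_i .
\end{equation}
We keep all the covers $E_i\to\PP^1$ fixed, along with the points $p_i$ for $i\notin S$. We let the points $p_i$ with $i\in S$ move. This gives a family of admissible covers over a dense open subset $T$ of $T_0\times\prod_{i\in S}E_i$.

\subsection{The limit of the map $u_\lambda$}
The stack of admissible $W$-covers is smooth \cite{ACV}. On the open part where the cover is \'etale over the nodes, it is \'etale over the moduli space of stable pointed curves of genus zero. Choose a connected affine \'etale chart $B$ of this part which meets the image of $T$. Replacing $T$ by a connected variety \'etale over it, we get a morphism $T\to B$. By Lemma \ref{Restrict} this replacement preserves \eqref{nonzero}. Let $\s{X}\to B$ be the family of covers. Its total space is smooth, since near a node it is \'etale over the universal curve of genus zero.

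\begin{lem}\label{Limit}
After shrinking $B$ around the image of $T$, the varieties $P(X)$ extend to a polarized abelian scheme $\s{P}\to B$, and the maps $u_\mu$, $\mu\in Q$, extend to morphisms $\s{X}\to\s{P}$. Over $T$ there are an isogeny
\[
\s{P}_T\to\s{J}\times\prod_{i\in I}E_i
\]
and an integer $N>0$ such that, after composing with this isogeny,
\begin{equation}\label{position}
u_\mu|_{\s{X}_0}=N\sum_{j=1}^3y_j(\mu)\,\pi_j+c(\mu)+2N\sum_{i\in I}\gamma_i(\mu)\,p_i ,
\end{equation}
where $c(\mu)$ is a section of $\s{J}$ over $T_0$. The restriction of $u_\mu$ to $E_i$ is a translate of a multiple of the inclusion of $E_i$ if $i\in I$, and is constant on fibres otherwise.
\end{lem}
\begin{proof}
The scheme $\Pic^0_{\s{X}/B}$ of line bundles of multidegree zero is semi-abelian \cite[\S9.4]{BLR}. Let $\s{P}$ be the fibrewise identity component of the $W$-invariants in $\Pic^0_{\s{X}/B}\otimes Q$. It is a semi-abelian scheme of relative dimension $g$.

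Over $T$, restrict line bundles to $X_0$ and to the $E_i$ with $i\in I$. Then apply $L\otimes\mu\mapsto 3y_1(\mu)\,\pi_{1*}L$ on $X_0$ and $L\otimes\mu\mapsto 3\langle\mu,\alpha_i\rangle L$ on $E_i$. This defines a homomorphism $\phi\colon\s{P}_T\to\s{J}\times\prod_{i\in I} E_i$. For smooth points $x,x'$ on the same component of a fibre $X$, consider the point
\[
d_\mu(x,x'):=|W|\sum_{w\in W}[wx-wx']\otimes w\mu
\]
of $\s{P}$. Only those $w$ which preserve the component contribute to its image under $\phi$. With $N=6|W|$ we get
\begin{equation}\label{differences}
\phi\, d_\mu(x,x')=
\begin{cases}
N\sum_j y_j(\mu)\,\big(\pi_j(x)-\pi_j(x')\big)&\text{on } X_0,\\
N\langle\mu,\alpha_i\rangle\,(x-x')&\text{on } E_i,\ i\in I,\\
0&\text{on } E_i,\ i\notin I.
\end{cases}
\end{equation}
These points generate the target, which has relative dimension $g$. So the fibres of $\s{P}$ over $T$ are abelian varieties and $\phi$ is an isogeny. After shrinking $B$, the scheme $\s{P}$ is abelian. A polarization of its generic fibre extends over $B$ since $B$ is normal.

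A rational section of an abelian scheme over a smooth variety is everywhere defined \cite[\S8.4]{BLR}, so $u_\mu$ extends to $\s{X}$. By continuity it is additive in $\mu$, satisfies \eqref{equivariance}, and satisfies $u_\mu(x)-u_\mu(x')=d_\mu(x,x')$. It follows from \eqref{differences} that
\[
\phi u_\mu|_{\s{X}_0}=N\sum_jy_j(\mu)\,\pi_j+c_0(\mu),\qquad
\phi u_\mu|_{E_i}=N\langle\mu,\alpha_i\rangle\,\mathrm{id}_{E_i}+c_i(\mu),
\]
with sections $c_0(\mu)$ and $c_i(\mu)$ over $T$ which are additive in $\mu$. Here and below, terms involving $\mathrm{id}_{E_i}$ or $p_i$ are omitted when $i\notin I$.

The first terms on the right satisfy \eqref{equivariance} for $W_0$ and for $s_i$, respectively. Hence $c_0$ is $W_0$-invariant and $c_i$ is $s_i$-invariant. So $c_0(\alpha_1)$, $c_0(\alpha_2)$ and $c_i(\alpha_i)$ are $2$-torsion, and we make them zero by doubling $\phi$ and $N$. Evaluating $\phi u_{\alpha_i}$ at the node $x_i=p_i$ now gives
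\[
c_0(\alpha_i)=2Np_i-N\sum_jy_j(\alpha_i)\,\pi_j(x_i)\qquad(3\leq i\leq r).
\]
Since $\mu=\sum_i\gamma_i(\mu)\alpha_i$, this proves \eqref{position}.
\end{proof}

\section{Computing the invariant}

\subsection{A product formula}
Let $\s{Z}_\lambda:=u_{\lambda*}[\s{X}]$, a cycle on $\s{P}$. Over $T$ we use the isogeny of Lemma \ref{Limit} to identify $\HH$ with $H_1(C)\oplus\bigoplus_{i\in I}H_1(E_i)$. The section $\theta$ is flat and of Hodge type. The monodromy on $H_1(C)$ is Zariski dense in $\Sp_6$, and the $E_i$ are pairwise non-isogenous. Hence $\theta$ is a linear combination of the canonical bivector $\theta_C$ and of generators of the lines $\Lambda^2H_1(E_i)$. Taking the part of degree three in $H_1(C)$ and of degree one in each $H_1(E_i)$, $i\in S$, therefore gives a well-defined projection
\[
\rho\colon\VV^{s+2}|_T\to\VV^3_C\otimes\bigotimes_{i\in S}H_1(E_i).
\]
We define polynomials of degree $s+2$ on $\f{h}$ by
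\[
f_S:=y_1y_2y_3\prod_{i\in S}\gamma_i,\qquad F_S(\lambda):=\sum_{w\in W}f_S(w\lambda).
\]

\begin{thm}\label{Product}
There is a rational number $\kappa\neq0$ such that, for all $\lambda\in Q$,
\[
\rho\big(\delta_s(\s{Z}_\lambda)|_T\big)=\kappa\,F_S(\lambda)\;\nu\times\prod_{i\in S}\xi_{E_i}.
\]
\end{thm}
\begin{proof}
The family $\s{X}\to B$ is flat with reduced fibres. So by \eqref{equivariance} the restriction of $\s{Z}_\lambda$ to $T$ is
\[
\frac16\sum_{w\in W}(u_{w\lambda})_*[\s{X}_0]+\frac12\sum_{i=3}^r\sum_{w\in W}(u_{w\lambda})_*[E_i\times T].
\]
We apply \eqref{integral} to each term. The rational tails are contracted. For an elliptic tail, $u_\mu^*\zeta$ is a multiple of $\xi_{E_i}$ plus a class pulled back from $T$. A term with nonzero integral over $E_i$ must contain $\xi_{E_i}^2$. It then has degree two in $H_1(E_i)$ and is killed by $\rho$.

On $\s{X}_0$, equations \eqref{additive} and \eqref{position} give
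\[
u_\mu^*\zeta=a_\mu+b_\mu+2N\sum_{i\in S}\gamma_i(\mu)\,\xi_{E_i}.
\]
Here $a_\mu$ is the pullback of $\zeta$ by the map $N\sum_jy_j(\mu)\pi_j$ to $\s{J}$, and $b_\mu:=c(\mu)^*\zeta$ comes from $T_0$. The constant points $p_i$ with $i\notin S$ contribute nothing. The part of $\int(u_\mu^*\zeta)^{s+2}$ seen by $\rho$ is thus
\[
\frac{(s+2)!}{3!}\,(2N)^{s-1}\prod_{i\in S}\gamma_i(\mu)\cdot\left(\int a_\mu^3+3b_\mu\int a_\mu^2\right)\times\prod_{i\in S}\xi_{E_i}.
\]
The class $\int a_\mu^2$ is a flat section of $\Lambda^2H_1(C)$, hence a multiple of $\theta_C$. So the second term in the parentheses vanishes in $\VV^3_C$.

The class $a_\mu$ is linear in $(y_1,y_2,y_3)$, where $y_1+y_2+y_3=0$. Therefore the image of $\int a_\mu^3$ in $H^1(T_0,\VV^3_C)$ is a cubic form in these variables. It is invariant under $W_0$, which acts on the fibres of $\s{X}_0$, and so it is a multiple of $y_1y_2y_3$. To find the multiple, take $(y_1,y_2,y_3)=(2,-1,-1)$. Then $\sum_jy_j\pi_j$ is $3\pi_1$ minus the trigonal class. Translations do not change the image in $\VV^3_C$, as we have just seen, and $\pi_1$ has degree two. The value at this point is therefore $2(3N)^3\nu$, and the cubic form is $27N^3y_1y_2y_3\,\nu$. Summing over $\mu=w\lambda$ gives the formula.
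\end{proof}

\subsection{Nonvanishing of the Weyl average}
Let $\f{h}_0$ be the orthogonal complement of $\alpha_1$ and $\alpha_2$. The functions $a_i:=\langle\alpha_i,\cdot\rangle$, $3\leq i\leq r$, restrict to coordinates on $\f{h}_0$. Let $\Phi$ be a homogeneous $W$-invariant polynomial of degree $s+2$, and expand it with respect to the decomposition $\f{h}=\f{h}_0^\perp\oplus\f{h}_0$. Its part of degree three on $\f{h}_0^\perp$ is $W_0$-invariant. So this part equals $y_1y_2y_3\cdot q_\Phi$ for a polynomial $q_\Phi(a_3,\ldots,a_r)$ on $\f{h}_0$.

\begin{lem}\label{Criterion}
If the monomial $\prod_{i\in S}a_i$ occurs in $q_\Phi$, then $F_S\neq0$.
\end{lem}
\begin{proof}
Use the inner product to turn polynomials into differential operators with constant coefficients. For $i\geq3$, the form $\gamma_i$ becomes the derivative $\partial/\partial a_i$ along $\f{h}_0$. The operator attached to $y_1y_2y_3$ differentiates along $\f{h}_0^\perp$ and sends $y_1y_2y_3$ to a positive number. So the operator attached to $f_S$ does not kill $\Phi$. As $\Phi$ is invariant, the operator attached to $F_S$ sends it to $|W|$ times the same number.
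\end{proof}

We now make the choices of \S\ref{Degenerate} for the five pairs $(g,s)$ in \eqref{range}.

\subsubsection{The case $s=2$ and $g\in\{4,5\}$}
Take $R=D_4$, with standard coordinates $z_1,\ldots,z_4$ and
\[
\alpha_1=e_1-e_2,\quad\alpha_2=e_2-e_3,\quad\alpha_3=e_3-e_4,\quad\alpha_4=e_3+e_4 .
\]
For $\Phi=z_1z_2z_3z_4$ we have $q_\Phi=z_4=\frac12(a_4-a_3)$. We take $S=\{4\}$, with $I=\{4\}$ if $g=4$ and $I=\{3,4\}$ if $g=5$.

\subsubsection{The case $s=3$ and $g=5$}
Take $R=D_5$, with $\alpha_1,\ldots,\alpha_4$ as before and $\alpha_5=e_3-e_5$. For $\Phi=z_1\cdots z_5$ we have
\[
q_\Phi=z_4z_5=\tfrac12(a_4-a_3)\big(\tfrac12(a_3+a_4)-a_5\big).
\]
The coefficient of $a_3a_5$ is $\frac12$, so we take $S=I=\{3,5\}$.

\subsubsection{The case $s\in\{3,4\}$ and $g=6$}
Take $R=E_6$, and write $\f{h}$ as the orthogonal sum of three $A_2$-planes with weights $\varepsilon_i$, $\varepsilon'_j$, $\varepsilon''_k$ and coordinates $y$, $y'$, $y''$. The roots are those of the three planes together with the vectors $\pm(\varepsilon_i+\varepsilon'_j+\varepsilon''_k)$. We complete $\alpha_1,\alpha_2$ to a simple system by
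\[
\alpha_3=\varepsilon'_1-\varepsilon'_2,\quad\alpha_4=\varepsilon'_2-\varepsilon'_3,\quad
\alpha_5=\varepsilon''_2-\varepsilon''_3,\quad\alpha_6=\varepsilon_3+\varepsilon'_3+\varepsilon''_3 .
\]
The $27$ linear forms $y_i-y'_j$, $y'_j-y''_k$, $y''_k-y_i$ are permuted by $W$. Let $\Phi_m$ be the sum of their $m$-th powers. Write $\sigma_m$ for the $m$-th power sum of three variables. Since $\sigma_3(y)=3y_1y_2y_3$, we find
\[
q_{\Phi_5}=30\big(\sigma_2(y')-\sigma_2(y'')\big),\qquad
q_{\Phi_6}=-60\big(\sigma_3(y')+\sigma_3(y'')\big).
\]
On $\f{h}_0$ the coordinates $y'$ depend only on $a_3$ and $a_4$. With $t:=a_6+\frac13(a_3+2a_4)$ we have $y''=(-2t-a_5,\ t+a_5,\ t)$, and so
\[
\sigma_2(y'')=6t^2+6a_5t+2a_5^2,\qquad\sigma_3(y'')=-6t^3-9a_5t^2-3a_5^2t .
\]
Hence $a_5a_6$ has coefficient $-180$ in $q_{\Phi_5}$, and $a_3a_5a_6$ has coefficient $360$ in $q_{\Phi_6}$. We take $I=\{3,5,6\}$, with $S=\{5,6\}$ if $s=3$ and $S=I$ if $s=4$.

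\medskip
In each case Lemma \ref{Criterion} provides $\lambda\in Q$ with $F_S(\lambda)\neq0$. By Theorem \ref{Product} and \eqref{nonzero}, the class $\delta_s(\s{Z}_\lambda)|_T$ is then generically nonzero.

\subsection{Test families}
We now record the only features of this construction which are needed later.

\begin{dfn}
A \textbf{test family} of level $s$ consists of morphisms $T\to B\xrightarrow{\,m\,}\s{M}$ of smooth connected varieties and a cycle $\s{Z}$ of codimension $g-1$ on the pullback of the universal abelian variety to $B$, such that:
\begin{enumerate}
\item $m$ is dominant and generically finite;
\item the image of $T$ in $\s{M}$ has dimension at most one;
\item $\delta_s(\s{Z})|_T$ is generically nonzero.
\end{enumerate}
\end{dfn}

\begin{prop}\label{Test}
Let $(g,s)$ satisfy \eqref{range}, and let $U\subset\s{M}$ be a dense open subset. Then there is a test family of level $s$ for which the image of $T$ meets $U$.
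\end{prop}
\begin{proof}
Start with $T\to B$, $\s{P}$ and $\s{Z}_\lambda$ as above. After a finite \'etale base change, $\s{P}$ is isogenous, compatibly with polarizations, to a principally polarized abelian scheme with level structure. We push $\s{Z}_\lambda$ forward and obtain a map $m\colon B\to\s{M}$.

We can arrange that a given point of $T$ maps into $U$. Indeed, the isogenies of one fibre which preserve the polarization up to a scalar all spread out after finite \'etale base change. Their targets are dense in $\s{M}$, because $\Sp_{2g}(\QQ)$ is dense in $\Sp_{2g}(\mathbb{R})$.

The map $m$ is dominant by Proposition \ref{Dominant}. Condition (2) holds because $\s{P}_T$ is isogenous to a pullback from the curve $T_0$. Condition (3) survives \'etale base change by Lemma \ref{Restrict}.

If $g=6$, then $\dim B=21=\dim\s{M}$ and we are done. Otherwise, suppose that $\dim B>\dim\s{M}$, and let $T'$ be the closure of the image of $T$ in $B$. We have $\dim T'\leq s<\dim\s{M}$. By Bertini's theorem, a general hypersurface section of $B$ of large degree containing $T'$ is irreducible, is smooth at the generic point of $T'$, and dominates $\s{M}$. Replace $B$ by the smooth locus of such a section, shrink $T$ accordingly, and repeat until $m$ is generically finite.
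\end{proof}

\section{Infinitely many cycles}

\subsection{The main theorem}

\begin{thm}\label{MainThm}
Let $(g,s)$ satisfy \eqref{range}. Then the image of
\[
\delta_s\colon\CH^{g-1}(A)_{(s)}\to\s{H}^s(\VV^{s+2})
\]
is infinite-dimensional. Consequently, $\CH^{g-1}(A)_{(s)}$ is infinite-dimensional modulo $D^*(A)$.
\end{thm}
\begin{proof}
We choose test families $(T_n\to B_n\xrightarrow{m_n}\s{M},\ \s{Z}_n)$ for $n\geq1$ inductively. Let $U_i\subset\s{M}$ be a dense open subset over which $m_i$ is finite and \'etale. By Proposition \ref{Test} we may require the image of $T_n$ to meet $U:=U_1\cap\cdots\cap U_{n-1}$. For each $n$, fix a $K$-embedding of the function field of $B_n$ in $\overline{K}$. Then $\s{Z}_n$ defines a cycle $Z_n$ on $A$. We claim that the classes $\delta_s(Z_n)$ are linearly independent.

Suppose that $\sum_{i\leq n}c_i\,\delta_s(Z_i)=0$ with $c_n\neq0$. The chosen embeddings determine a component $\widetilde{B}$ of
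\[
m_1^{-1}(U)\times_U\cdots\times_U m_n^{-1}(U).
\]
It is finite and \'etale over $m_n^{-1}(U)$, hence smooth. By Lemma \ref{Restrict}(2), the class $\sum_ic_i\,\delta_s(\s{Z}_i)$ on $\widetilde{B}$ is generically zero. Let $\widetilde{T}$ be a component of $T_n\times_{B_n}\widetilde{B}$, which is nonempty and \'etale over $T_n$. By Lemma \ref{Restrict}(1), the pullback of this class to $\widetilde{T}$ is generically zero too.

For $i<n$, the image of $\widetilde{T}$ in $B_i$ is finite over its image in $U$, so it has dimension at most one. Since $s\geq2$, Lemma \ref{Restrict}(3) shows that $\delta_s(\s{Z}_i)$ is generically zero on $\widetilde{T}$. Hence so is $\delta_s(\s{Z}_n)$. By Lemma \ref{Restrict}(2) this contradicts condition (3) for $T_n$.

This proves the claim, and $\delta_s(Z_n)$ depends only on the component of $Z_n$ of level $s$. The last assertion follows from Lemma \ref{Ordinary}.
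\end{proof}

\begin{cor}\label{Codim4}
For $g=6$, the space $\CH^4(A)_{(3)}$ is infinite-dimensional modulo $D^*(A)$.
\end{cor}
\begin{proof}
By K\"unnemann's hard Lefschetz theorem \cite{Ku}, multiplication by a symmetric ample divisor class is an isomorphism $\CH^4(A)_{(3)}\to\CH^5(A)_{(3)}$. It preserves $D^*(A)$.
\end{proof}

\subsection{The remaining levels}
The next statement holds in every dimension $g$.

\begin{prop}\label{Vanishing}
Let $Z\in\CH^p(A)$, and let $k=s+2\ell\leq g$ with $s\geq 0$ and $\ell\geq1$. The component of $\cl_s(Z)$ in $\s{H}^s(\VV^k)$ vanishes if
\begin{equation}\label{bound}
s<\ell(g-k)+\frac{\ell(\ell+1)}{2}.
\end{equation}
In particular, for $4\leq g\leq6$ it vanishes unless $k=s+2$ and $(g,s)$ satisfies \eqref{range}.
\end{prop}
\begin{proof}
Spread $Z$ out over an affine variety $U$ \'etale over $\s{M}$. Its class lifts to the degree $2p$ hypercohomology of the complex $\Omega^{\geq p}_{\s{A}}$ of holomorphic forms. For a variation of Hodge structure $\s{V}$ on $U$, let $F^p\DR(\s{V})$ be the complex with terms $\Gamma(U,\Omega^a_U\otimes F^{p-a}\s{V})$. Filtering $\Omega^{\geq p}_{\s{A}}$ by the number of differentials from the base gives a spectral sequence with
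\[
E_2^{a,b}=H^a\big(F^p\DR(R^b\pi_*\CC)\big),
\]
on which $[n]^*$ acts as $n^b$. So it degenerates, and it splits compatibly with \eqref{LH}. Let $\s{V}$ be the primitive cohomology of degree $k$. By the Lefschetz decomposition, the component in question then comes from $H^s(F^{s+\ell}\DR(\s{V}))$.

The graded pieces of $F^{s+\ell}\DR(\s{V})$ are the global sections of $\s{O}_U$-linear complexes, whose terms of degree $s$ are $\Omega^s_U\otimes\s{V}^{j,k-j}$ with $j\geq\ell$. The fibres of these complexes compute parts of the Lie algebra cohomology $H^*(\f{n},V)$. Here $V$ is the fibre of $\s{V}$, and $\f{n}$ is the tangent space of the Siegel space, which is the nilradical of the Siegel parabolic.

By Kostant's theorem \cite{Ko}, $H^s(\f{n},V)$ is a sum of irreducible $\mathrm{GL}_g$-modules indexed by the subsets $J\subset\{1,\ldots,g\}$ with $\sum_{i\in J}(g+1-i)=s$. The Weyl group element attached to $J$ changes the signs of the coordinates in $J$. Since $V$ has highest weight $(1^k,0^{g-k})$, the summand indexed by $J$ lies in $\Lambda^s\f{n}^\vee\otimes V^{j,k-j}$ with $j=|J\cap\{1,\ldots,k\}|$. If $j\geq\ell$, then
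\[
s\geq(g-k+1)+\cdots+(g-k+\ell),
\]
contrary to \eqref{bound}. So all graded pieces are exact in degree $s$, and $H^s(F^{s+\ell}\DR(\s{V}))=0$ because $U$ is Stein.

For $\ell=1$, the inequality \eqref{bound} says that $2s+1<g$. For $\ell\geq2$ it can fail only if $s\geq3$, and then $g\geq k\geq7$.
\end{proof}

\subsection{Generators of the Chow ring}

\begin{thm}\label{NotFG}
Let $4\leq g\leq6$. Then $\CH^*(A)$ is not finitely generated as an algebra over $D^*(A)$.
\end{thm}
\begin{proof}
Let $s$ be the least integer with $2s+1\geq g$, so that $(g,s)$ satisfies \eqref{range}. By Proposition \ref{Vanishing}, every cycle of level less than $s$ has an ordinary class. Cycles of negative level have class zero, and the class of a cycle of level zero is a multiple of a power of $\theta$.

Suppose that the ring is generated by divisors and by cycles $Z_1,\ldots,Z_n$. We may assume that each generator has a single codimension and a single level. Divisors have level $0$ or $1$, which is less than $s$. Consider a monomial of level $s$ in the generators whose class is nonzero. If all its factors have level less than $s$, then its class is ordinary by Lemma \ref{Ordinary}. Otherwise it is the product of one $Z_i$ and of cycles of level zero, and its class is a multiple of $\theta^a\cl(Z_i)$ for some $a\leq g$. So the image of $\delta_s$ is finite-dimensional, which contradicts Theorem \ref{MainThm}.
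\end{proof}

\begin{rmk}
The cycles of Theorem \ref{MainThm} do not come from zero-cycles of the same level on other varieties either. Let $Y$ be smooth and projective of dimension $d$ over $\overline{K}$. Let $z$ be a zero-cycle on $Y$ whose class, after spreading out, lies in the $s$-th step of the Leray filtration, and let $\Gamma$ be a correspondence which takes it to a one-cycle on $A$. Then $\delta_s(\Gamma_*z)$ is the image of a class with coefficients in $H^{2d-s}(Y)$ under a morphism of variations of Hodge structure to a Tate twist of $\VV^{s+2}$. The source has Hodge level at most $s$, while the target is irreducible of Hodge level $s+2$. Hence $\delta_s(\Gamma_*z)=0$. The higher Griffiths groups studied in \cite{Ik,QE} are defined by dividing out cycles of this kind.
\end{rmk}

\end{document}
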